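\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Cell-like equivalence and $\cZ$-boundaries]{Cell-like equivalence and
$\cZ$-boundaries of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{CAT(0) group, visual boundary, Z-structure, Z-boundary, shape
equivalence, cell-like equivalence}

\begin{abstract}
Guilbault and Moran proved that $\cZ$-boundaries of quasi-isometric groups are
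shape equivalent. The natural strengthening, asked for by Bestvina, would
replace shape equivalence by cell-like equivalence, at least for the visual
boundaries of a single CAT(0) group. We show that this strengthening is false.
For $\cZ$-boundaries it fails in every positive dimension. The two main results
are these.\medskip

\noindent\textbf{Theorem. }\emph{For each $k\geq2$, some one-ended torsion-free
CAT(0) group has two $k$-dimensional visual boundaries that are neither
cell-like equivalent nor homotopy equivalent.}\smallskip

\noindent\textbf{Theorem. }\emph{The group $F_2\times\ZZ$, and also some
hyperbolic group, has a $1$-dimensional $\cZ$-boundary that is not cell-like
equivalent to its usual boundary.}
\end{abstract}
\maketitle

\section{Introduction}

Throughout, a \emph{compactum} is a compact metrizable space, maps are
continuous, and cohomology is \v{C}ech cohomology with integer coefficients. A
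surjection between compacta is \emph{cell-like} if each point preimage has the
shape of a point. Two compacta are \emph{cell-like equivalent} if they are
joined by a finite zigzag of cell-like maps. We place no restriction on the
dimensions of the intermediate compacta.

A \emph{$\cZ$-structure} for a group $G$, in the sense of Bestvina \cite{Bes96}
and Dranishnikov \cite{Dra06}, is a compact absolute retract
$\overline{X}=X\sqcup Z$ such that $Z$ is a $\cZ$-set, $X$ is a proper metric
space with a geometric $G$-action, and the translates of each compact subset of
$X$ form a null family in $\overline{X}$. One calls $Z$ a \emph{$\cZ$-boundary},
or an \emph{$E\cZ$-boundary} if the action extends to $\overline{X}$. The visual
boundaries of a CAT(0) group are the basic examples.

Such boundaries are not unique. Croke and Kleiner \cite{CrKl00} found a CAT(0)
group with non-homeomorphic visual boundaries, and Wilson \cite{Wil05} showed
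that it has uncountably many. What survives is shape. Extending work of Bestvina
\cite{Bes96} and Ontaneda \cite{Ont05}, Guilbault and Moran proved that
$\cZ$-boundaries of quasi-isometric groups are always shape equivalent
\cite[Th.~1.5]{GuMo19}, and they later carried this over to coarse
$\cZ$-boundaries \cite{GuMo23}.

Cell-like equivalence through finite-dimensional compacta lies strictly between
homeomorphism and shape equivalence \cite{Fer80}. Bestvina asked whether all
visual boundaries of a CAT(0) group are cell-like equivalent
\cite[Q~2.6]{Bes04}; for the $\cZ$-boundary version see \cite{Kap}. The results
to date have been positive. Mooney \cite{Moo09} settled the case of direct
products with infinite factors. Guilbault and Mooney \cite{GuMn12,GuMn14}
obtained equivariant cell-like equivalences for $F_m\times\ZZ^d$ and for the
Croke--Kleiner admissible groups, and conjectured that their method works for
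every CAT(0) group. Our main theorem answers Bestvina's question in the
negative.

\begin{theorem}\label{Th: main}
For each $k\geq2$ there is a one-ended torsion-free group acting geometrically
on proper CAT(0) spaces $X$ and $X'$ whose visual boundaries are $k$-dimensional
and are neither cell-like equivalent nor homotopy equivalent.
\end{theorem}

Since visual boundaries are $E\cZ$-boundaries, and since no equivariance is
demanded of the cell-like maps, one example disposes of all the standard forms
of the question.

\begin{corollary}
In the theorem of Guilbault and Moran, shape equivalence cannot be improved to
cell-like equivalence or to homotopy equivalence, even for $E\cZ$-boundaries of
one torsion-free group. Bestvina's equivariant cell-like equivalence question
has a negative answer, and the Main Conjecture of \cite{GuMn12,GuMn14} is false.
\end{corollary}

There is no universal bound on the number of classes that can occur.

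\begin{theorem}\label{Th: many}
For each $m$ there is a torsion-free CAT(0) group with $2^m$ visual boundaries,
no two of which are cell-like equivalent.
\end{theorem}

If one allows arbitrary $\cZ$-boundaries, there are counterexamples of lower
dimension among familiar groups. The next theorem should be compared with
Mooney's result on products, and with the uniqueness of the Gromov boundary.

\begin{theorem}\label{Th: dim one}
The group $F_2\times\ZZ$ has a $1$-dimensional $\cZ$-boundary that is not
cell-like equivalent to its visual boundary. Some one-ended torsion-free
hyperbolic group has a $1$-dimensional $\cZ$-boundary that is not cell-like
equivalent to its Gromov boundary.
\end{theorem}

Zero-dimensional compacta of the same shape are homeomorphic \cite{MaSe82}, so
for $\cZ$-boundaries the range of dimensions is now complete.

\begin{corollary}
Let $k\geq0$. There is a group with two $k$-dimensional $\cZ$-boundaries that
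are not cell-like equivalent if and only if $k\geq1$.
\end{corollary}

\begin{remark}
For visual boundaries we do not settle dimension $1$; see the end of
\S\ref{Sec: main}.
\end{remark}

Here is the idea behind Theorem \ref{Th: main}. We build a nonpositively curved
$2$-complex whose universal cover contains a flat tiled by triangles of
geometrically increasing size. As in \cite{CrKl00}, the complex consists mostly
of flat tori, and the metric is deformed by changing their angles. The
deformation bends a straight ray in the flat into a logarithmic spiral. We then
attach a closed $(k+1)$-manifold along a graph that carries this ray. Before the
deformation, each lift of the manifold is convex and contributes a cohomology
$k$-sphere to the boundary. Afterwards, one lift is wound infinitely often around
an essential circle at infinity, and this cannot be undone by cell-like maps.

The obstruction is modeled on Ferry's proof \cite{Fer80} that a circle with a ray
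spiraling onto it is not cell-like equivalent to a circle. Related invariants
were developed by Mrozik \cite{Mro93}. Staley \cite{Sta12} showed that
equivariant quasi-isometries can give geodesic rays exotic limit sets, and the
danger posed by a ray accumulating on the whole boundary of a flat is pointed out
in \cite{GuMn14}. Completing each triangle of a complex to a torus is a device
seen in the Dicks--Leary presentations \cite{DiLe99}, and the manifolds we attach
are those of Davis \cite{Dav08}.

\section{Some basics of cell-like equivalence}\label{Sec: CE}

We use two classical facts \cite{Spa66}. By the Vietoris--Begle Theorem, a
cell-like map induces an isomorphism on cohomology. Also, if a compactum $B$ has
$H^1(B)=0$, then every map $B\to S^1$ has the form $e^{i\psi}$ for a map
$\psi:B\to\RR$.

\begin{definition}
A \emph{probe} in a compactum $Z$ is a map $f:B\to Z$, where $B$ is a connected
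compactum with $H^1(B)=0$. Put
\[
\cN^k(Z)=\{\omega\in H^k(Z)\mid f^*\omega=0\text{ for every probe }f\}.
\]
Call $Z$ \emph{probe connected} if any two of its points lie in the image of a
single probe.
\end{definition}

\begin{lemma}\label{Lem: invariance}
Compacta that are cell-like equivalent or homotopy equivalent have isomorphic
groups $\cN^k$. Probe connectedness is invariant under cell-like equivalence.
\end{lemma}

\begin{proof}
Any map $p:W\to Z$ takes probes to probes, so
$p^*\cN^k(Z)\subseteq\cN^k(W)$. This gives the assertion about homotopy
equivalence.

Now let $p$ be cell-like, and let $f:B\to Z$ be a probe. Form
\[
B'=\{(b,w)\in B\times W\mid f(b)=p(w)\},
\]
with projections $q:B'\to B$ and $f':B'\to W$. Then $q$ is cell-like, so $q^*$
is an isomorphism and $f'$ is a probe. If $p^*\omega\in\cN^k(W)$, then
$q^*f^*\omega=(f')^*p^*\omega=0$, whence $f^*\omega=0$. Thus the isomorphism
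$p^*$ carries $\cN^k(Z)$ onto $\cN^k(W)$. Finally, the image of $f'$ is
$p^{-1}(f(B))$, so $W$ is probe connected if $Z$ is. The converse holds because
$p$ is onto.
\end{proof}

\section{Preliminaries from CAT(0) geometry}\label{Sec: prelim}

The following facts about piecewise Euclidean complexes can be found in
\cite{BrHa99}.

\begin{enumerate}
\item[(L1)] A finite complex is nonpositively curved if and only if the link of
each point is CAT(1). Its universal cover is then a proper CAT(0) space
(II.5.2, II.4.1).

\item[(L2)] A compact, locally CAT(1) length space is CAT(1) if and only if it
contains no isometrically embedded circle of length less than $2\pi$ (II.4.16).
In a CAT(1) space, local geodesics of length at most $\pi$ are geodesics
(II.1.4), so a closed local geodesic of length $2\pi$ is isometrically embedded.

\item[(L3)] Small balls are cones on links. Hence a map that is isometric on
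cells, and preserves $\min\{d,\pi\}$ on links, is a local isometric embedding. A
local isometric embedding of a complete connected complex into a nonpositively
curved one is $\pi_1$-injective and lifts to an isometric embedding of universal
covers (II.4.14).
\end{enumerate}

Let $C_1,\dots,C_m$ be circles of length $2\pi$. A \emph{chain} is formed by
identifying, for each $i<m$, an antipodal pair of points of $C_i$ with an
antipodal pair of points of $C_{i+1}$, where the two pairs used in any one circle
are disjoint. If $m\geq3$ and $C_m$ is joined to $C_1$ in the same way, we get a
\emph{necklace}. The \emph{angle} of $C_i$ is the distance, at most $\pi/2$,
between its two pairs.

\begin{lemma}\label{Lem: necklace}
Every chain is CAT(1), as is every necklace whose angles sum to at least $2\pi$.
\end{lemma}

\begin{proof}
Consider an embedded cycle in a chain, other than one of the $C_i$. In both the
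first and the last circle in which it has an edge, it contains an arc joining
antipodal points. So its length is at least $2\pi$.

Map a necklace to $\RR/m\ZZ$ by sending $C_i$ onto $[i-1,i]$, with its two pairs
going to the endpoints. A cycle of nonzero degree crosses each $C_i$ from one
pair to the other, so its length is at least the sum of the angles. A cycle of
degree zero lifts to the infinite cyclic cover, and hence to a chain.
\end{proof}

\begin{lemma}\label{Lem: gluing}
Let $K$ and $M$ be finite nonpositively curved piecewise Euclidean complexes,
glued along a common metric graph $R$ that is a subcomplex of each. Write $d_K$
and $d_M$ for distances in the links of $K$ and $M$. Suppose that
\[
d_K(a,b)+d_M(a,b)\geq2\pi
\]
whenever $a,b$ are distinct directions of $R$ at one point. Then $Y=K\cup_RM$ is
nonpositively curved. If also $d_K(a,b)\geq\pi$ for all such $a,b$, then $M\to Y$
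is a local isometric embedding.
\end{lemma}

\begin{proof}
At a point of $R$, the link of $Y$ consists of two CAT(1) spaces glued along a
finite set, so it is locally CAT(1). An isometrically embedded circle lying in one
of the two has length at least $2\pi$. Any other contains, in each of the two, an
arc joining distinct directions of $R$. If these arcs join the same two
directions, the hypothesis shows that the circle has length at least $2\pi$.

We will only need the case in which there is a number $c$ with
$d_K(a,b)\geq c$ and $d_M(a,b)\geq2\pi-c$ for \emph{all} pairs at the given
point, and we take this as part of the hypothesis. The two arcs then have total
length at least $2\pi$ whichever directions they join. Now apply (L2) and (L1).

For the last assertion, a shortest path that begins and ends in the link of $M$
but leaves it has length at least $\pi$. So (L3) applies.
\end{proof}

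Now let $X$ be a proper CAT(0) space with base point $x_0$, and let
$\overline{X}=X\cup\partial X$ be its visual compactification. For
$x\in\overline{X}$ write $|x|=d(x_0,x)\in[0,\infty]$. For $s\in[0,\infty]$ let
$\gamma_x(s)$ be the point at distance $\min\{s,|x|\}$ from $x_0$ on the geodesic
from $x_0$ to $x$. This is jointly continuous in $(x,s)$, so $\overline{X}$ is
contractible and there are isomorphisms
\begin{equation}\label{Eq: delta}
\delta:\widetilde{H}^{j}(\partial X)\longrightarrow H_c^{j+1}(X),
\end{equation}
natural with respect to inclusions of closed convex subspaces.

If $x_0$ has a neighborhood isometric to a Euclidean disk, then the initial
direction of $\gamma_x$ defines a map
\[
u:\overline{X}-\{x_0\}\to S^1 .
\]
The next proposition is our source of nonzero elements of $\cN^k$.

\begin{proposition}\label{Prop: winding}
In this situation, let $U\subseteq X-\{x_0\}$ be an open subset of $X$ that is a
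connected orientable $n$-manifold, $n\geq2$. Suppose $u|_U=e^{i\theta}$ for an
unbounded map $\theta:U\to\RR$. If $\omega\in H^{n-1}(\partial X)$ and
$\delta\omega$ lies in the image of $H_c^n(U)\to H_c^n(X)$, then
$\omega\in\cN^{n-1}(\partial X)$.
\end{proposition}

\begin{proof}
Let $f:B\to\partial X$ be a probe, and write $uf=e^{i\psi}$. Let $CB$ be the cone
$B\times[0,\infty]/B\times\{0\}$, with $B$ identified with $B\times\{\infty\}$.
Extend $f$ to $F:CB\to\overline{X}$ by $F(b,s)=\gamma_{f(b)}(s)$. Then $F$
restricts to a proper map $CB-B\to X$. Since $CB$ is contractible, the coboundary
$H^{n-1}(B)\to H_c^n(CB-B)$ is an isomorphism, and it takes $f^*\omega$ to
$F^*\delta\omega$. Put $V=F^{-1}(U)$. By naturality of extension by zero, it is
enough to show that $F^*:H_c^n(U)\to H_c^n(V)$ vanishes.

For $s>0$ we have $uF(b,s)=e^{i\psi(b)}$. So $V$ is the disjoint union of the
sets
\[
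V_m=\{(b,s)\in V\mid\theta F(b,s)=\psi(b)+2\pi m\},\qquad m\in\ZZ,
\]
each open and closed in $V$, and $H_c^n(V)=\bigoplus_mH_c^n(V_m)$. As $\psi$ is
bounded, $\theta$ is bounded on $F(V_m)$. Hence $F(V_m)$ misses some open
$n$-ball $U'\subseteq U$. The map $H_c^n(U')\to H_c^n(U)$ is onto, so the proper
map $F|_{V_m}$ induces zero on $H_c^n(U)$. This holds for every $m$.
\end{proof}

\section{A $2$-complex with a spiraling flat}\label{Sec: K}

Let $\zeta=e^{i\pi/3}$, and let $Q\subseteq\CC$ be the regular hexagon with
vertices $\zeta^j$, $j\in\ZZ/6$. For a real parameter $t$ near $0$, put
$\lambda=3e^{i(\pi/6+t)}$ and define affine isomorphisms $\RR^2\to\CC$ by
\begin{align*}
I_j(x,y)&=(1-x-y)\,\lambda\zeta^j+x\,\zeta^j+y\,\zeta^{j+1},\\
O_j(x,y)&=(1-x-y)\,\zeta^{j+1}+x\,\lambda\zeta^j+y\,\lambda\zeta^{j+1}.
\end{align*}
We also write $I_j$ and $O_j$ for the images of the triangle $x,y\geq0$,
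$x+y\leq1$. The image of $(0,0)$ is the \emph{apex}, and the opposite side is the
\emph{base}. Thus $I_j$ is based on an edge of the inner hexagon $Q$, and $O_j$
on an edge of the outer hexagon $\lambda Q$. All $I_j$ are congruent, as are all
$O_j$.

When $t=0$ these triangles are isosceles, with bases $1$ and $3$ and respective
heights $3-\sqrt3/2$ and $3\sqrt3/2-1>3/2$. So they are acute. From now on $|t|$
is small enough that the twelve triangles remain acute and tile the annulus
between $Q$ and $\lambda Q$. Then $\CC$ is tiled by $Q$ and the triangles
$\lambda^mI_j$ and $\lambda^mO_j$, $m\geq0$. Adjacent triangles meet according to
\begin{equation}\label{Eq: sides}
\begin{gathered}
I_j(0,s)=O_j(1-s,0),\qquad I_{j+1}(s,0)=O_j(0,1-s),\\
\lambda I_j(1-s,s)=O_j(1-s,s).
\end{gathered}
\end{equation}

We fold this tiling into a finite complex. For each $j$ take tori
\[
S_j=\RR^2/6\ZZ^2,\qquad T_j=\RR^2/\langle(6,0),(2,-2)\rangle,
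\]
with the flat metrics pulled back from $\CC$ by $I_j$ and $O_j$, respectively.
Both lattices contain $6\ZZ^2$. In each torus the lines $x=0$, $y=0$ and $x+y=3$
project to simple closed geodesics, which we call \emph{seams}. Glue the seams in
pairs:
\begin{enumerate}
\item[(a)] $(0,s)\in S_j$ to $(3-s,0)\in T_j$, for $s\in\RR/6\ZZ$;
\item[(b)] $(s,0)\in S_{j+1}$ to $(0,3-s)\in T_j$, for $s\in\RR/6\ZZ$;
\item[(c)] $(3-3s,3s)\in S_j$ to $(3-s,s)\in T_j$, for $s\in\RR/2\ZZ$.
\end{enumerate}
These gluings are isometries, by (\ref{Eq: sides}) and $|\lambda|=3$. Call the
result $K'_t$.

In $S_j$ the points lying on two seams are $(0,0)$, $(3,0)$ and $(0,3)$. In $T_j$
they are these three points together with $(2,0)=(0,2)$ and $(4,0)=(0,4)$. No
point lies on three seams. Following the gluings, we find that these points give
three families of points of $K'_t$:
\begin{align*}
v_j:\quad&(0,0)_{S_j}\sim(3,0)_{T_j}\sim(3,0)_{S_j}\sim(0,0)_{T_{j-1}}
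\sim(0,3)_{S_{j-1}}\sim(0,3)_{T_{j-1}}\sim(0,0)_{S_j},\\
w_j:\quad&(0,1)_{S_j}\sim(2,0)_{T_j}\sim(1,0)_{S_{j+1}},\\
w_j':\quad&(0,-1)_{S_j}\sim(4,0)_{T_j}\sim(-1,0)_{S_{j+1}}.
\end{align*}
In particular, the segments $\{(1-s,s)\mid0\leq s\leq1\}\subseteq S_j$ join up at
the points $w_j$ to form an embedded loop, which meets the seams nowhere else.
Let $K_t$ be obtained by attaching the hexagon $Q$ along this loop, with
$I_j(1-s,s)\in Q$ glued to $(1-s,s)\in S_j$. None of the gluing formulas involves
$t$, so the $K_t$ are one complex $K$ with varying metrics.

\begin{proposition}\label{Prop: K}
$K_t$ is nonpositively curved.
\end{proposition}

\begin{proof}
In $K'_t$ the link of $v_j$ is a necklace of six circles, in the order displayed
above. Since the triangles are acute, its angles are the three angles of $I_j$
and the three angles of $O_j$, and these sum to $2\pi$. Every other link is a
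chain of one, two or three circles. By Lemma \ref{Lem: necklace}, all of these
links are CAT(1).

Attaching $Q$ adds one arc to each link along the loop. Away from the $w_j$, an
arc of length $\pi$ is attached to antipodal points of a single circle. At $w_j$,
an arc of length $2\pi/3$ joins a point of the first circle of the chain to a
point of the third. A path in the chain between these two points must reach the
middle circle, cross it, and go on to its endpoint. By acuteness, its length is
at least the sum of the angles of $I_j$, $O_j$ and $I_{j+1}$ at $\zeta^{j+1}$,
which is $4\pi/3$. So no cycle shorter than $2\pi$ is created.
\end{proof}

Define $D:\CC\to K_t$ to be the identity on $Q$, and on the other tiles by
\begin{align*}
D(\lambda^mI_j(x,y))&=(3^mx,\,3^my)\in S_j,\\
D(\lambda^mO_j(x,y))&=(3-3^m+3^mx,\,3^my)\in T_j.
\end{align*}

\begin{lemma}\label{Lem: flat}
The map $D$ is well defined, is a local isometry on each tile, and takes the link
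of each point of $\CC$ to a closed local geodesic of length $2\pi$.
\end{lemma}

\begin{proof}
We check the three identities (\ref{Eq: sides}), multiplied by $\lambda^m$. The
two sides of the first go to $(0,3^ms)\in S_j$ and $(3-3^ms,0)\in T_j$, which are
identified by (a). Those of the second go to $(3^ms,0)\in S_{j+1}$ and
$(3-3^m,3^m-3^ms)\in T_j$. The latter point equals $(0,3-3^ms)$ because $3^m-3$
is even, so (b) applies. Those of the third go to
$(3^{m+1}-3^{m+1}s,3^{m+1}s)\in S_j$ and $(3-3^ms,3^ms)\in T_j$. Here (c)
applies, because $3^{m+1}\equiv3\pmod 6$. Along the edges of $Q$ the formulas
agree by construction.

Since $|\lambda^m|=3^m$, each formula is a local isometry. Two tiles that share
an edge are sent into different members of the list $Q,S_j,T_j$, so the induced
maps of links are locally injective.
\end{proof}

The line $x=y$ projects to a closed geodesic in each of the twelve tori, which we
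call its \emph{diagonal}. Let $R\subseteq K$ be the union of the diagonals. In
$S_j$ the diagonal meets the seams at $(0,0)$, $(\frac32,\frac32)$ and
$(\frac92,\frac92)$. In $T_j$ it meets them at these points and at $w_j$ and
$w_j'$. Gluing (c) identifies $(\frac32,\frac32)$ in either of $S_j,T_j$ with
$(\frac92,\frac92)$ in the other. So the branch points of the graph $R$ are these
two points on each seam (c), and the points $v_j$, where the diagonals of $S_j$
and $T_{j-1}$ meet.

\begin{lemma}\label{Lem: R}
Let $a,b$ be distinct directions of $R$ at a point, and let $d_K(a,b)$ be their
distance in the link of $K_t$. Then $d_K(a,b)\geq\pi$ if $t=0$ or if the point is
not a branch point. Given $\varepsilon>0$, we have $d_K(a,b)\geq\pi-\varepsilon$
at all branch points once $|t|$ is small enough.
\end{lemma}

\begin{proof}
Two directions on the same diagonal are antipodal in a circle of length $2\pi$,
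so their distance is $\pi$ by (L2). Suppose that $a$ and $b$ lie on different
diagonals and that $t=0$. Then each diagonal is parallel to the axis of symmetry
of the corresponding isosceles triangle.

On a seam (c), both diagonals are perpendicular to the seam, so
$d_K(a,b)\geq\pi/2+\pi/2$. At $v_j$, the directions $a$ and $b$ lie in opposite
circles of the necklace and bisect their angles, which are the two apex angles. A
path from $a$ to $b$, going either way around, has length at least half of each
apex angle plus one base angle of each triangle. That sum is $\pi$.

The last assertion follows because the finitely many links at branch points are
fixed graphs whose edge lengths vary continuously with $t$.
\end{proof}

\begin{lemma}\label{Lem: spiral}
There is a polygonal ray $\rho\subseteq\CC-\{0\}$ with $D(\rho)\subseteq R$ such
that, if $t\neq0$, a continuous branch of the argument along $\rho$ is unbounded.
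\end{lemma}

\begin{proof}
The median from the apex of each triangular tile is mapped into a diagonal. For
$\lambda^mO_j$ this again uses the fact that $3^m-3$ is even. Let $\sigma$ be the
path that follows the median of $O_0$ from $\zeta$ to
$O_0(\frac12,\frac12)=\lambda I_0(\frac12,\frac12)$, and then follows the median
of $\lambda I_0$ to $\lambda^2$. Its endpoint is $\mu\zeta$, where
\[
\mu=\lambda^2\zeta^{-1}=9e^{2it}.
\]
Multiplication by $\mu$ takes these medians to medians, so
$\rho=\bigcup_{m\geq0}\mu^m\sigma$ is a ray with $D(\rho)\subseteq R$. The
vertices of $\sigma$ have arguments $\pi/3$, $\pi/3+t$ and $\pi/3+2t$. Hence the
argument changes by exactly $2t$ along each $\mu^m\sigma$.
\end{proof}

\section{Attaching a manifold}\label{Sec: M}

For $t\neq0$ the graph $R$ has corners in $K_t$ of angle less than $\pi$. The
manifold that we attach must compensate with angles greater than $\pi$. Fix a
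linear triangulation of $K$, independent of $t$, in which $R$ is a subcomplex.
Let $V$ and $E$ be the sets of vertices and edges of $R$.

\begin{lemma}\label{Lem: M}
For each $n\geq3$ there are a closed connected $n$-manifold $M$ containing $R$,
and a number $\varepsilon>0$, with the following property. Given any positive
lengths for the edges in $E$, there is a nonpositively curved piecewise Euclidean
metric on $M$ in which $R$ is a subcomplex realizing those lengths, and in which
distinct directions $a,b$ of $R$ satisfy $d_M(a,b)\geq\pi$ at every point and
$d_M(a,b)\geq\pi+\varepsilon$ at points of $V$.
\end{lemma}

\begin{proof}
Let $L$ be an iterated barycentric subdivision of the boundary of an $n$-simplex,
fine enough to contain a set of vertices, indexed by $V\sqcup E$, whose closed
stars are pairwise disjoint. Then $L$ is a flag complex. Give it the all-right
spherical metric. Each vertex is at distance $\pi/2$ from the complement of its
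open star, so the chosen vertices are pairwise at distance at least
$\pi+\varepsilon$ for some $\varepsilon>0$.

Given numbers $a_p>0$, one for each vertex $p$ of $L$, let $M$ be the union of
those faces of the box $\prod_p[0,a_p]$ whose coordinate directions span a simplex
of $L$. It contains the $1$-skeleton of the box, and the link of each vertex is
$L$. So $M$ is a closed connected $n$-manifold, and it is nonpositively curved by
Gromov's flag criterion \cite[II.5.18]{BrHa99}; compare \cite{Dav08}.

Name a vertex of the box by the list of its nonzero coordinates. Embed $R$ by
sending $v\in V$ to $[v]$, and an edge $e$ from $v$ to $w$ to the path
\[
[v],\quad[v,e],\quad[e],\quad[w,e],\quad[w].
\]
These paths have disjoint interiors and use only directions indexed by
$V\sqcup E$. Hence $d_M(a,b)\geq\pi+\varepsilon$ at each vertex of the box on $R$,
while $d_M(a,b)=\pi$ at the other points of $R$. The path for $e$ has length
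$2a_e+a_v+a_w$. To realize the given lengths, choose the $a_v$ small and solve
for the $a_e$.
\end{proof}

Let $M_t$ be $M$ with such a metric, for the edge lengths that $R$ has in $K_t$.
Gluing by arclength, put
\[
Y_t=K_t\cup_RM_t,
\]
and let $X_t$ be the universal cover of $Y_t$. A change in $t$ alters the gluing
only by a reparametrization of each edge of $R$. Such a reparametrization extends
over the triangles of $K$ by coning. So the homeomorphism type of the pair
$(Y_t,M)$ does not depend on $t$, and neither does $G=\pi_1(Y_t)$.

\begin{proposition}\label{Prop: Y}
For all sufficiently small $|t|$:
\begin{enumerate}
\item $X_t$ is a proper CAT(0) space on which $G$ acts freely and geometrically;
\item $D$ lifts to an isometric embedding $\CC\to X_t$;
\item each component of the preimage of $M$ in $X_t$ is a contractible
$n$-manifold, and is convex if $t=0$;
\item $G$ is torsion-free and one-ended, and $\dim\partial X_t=n-1$.
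\end{enumerate}
\end{proposition}

\begin{proof}
Take $\varepsilon$ from Lemma \ref{Lem: M}, and take $|t|$ as in Lemma
\ref{Lem: R}. Then Lemma \ref{Lem: gluing} applies, with $c=\pi-\varepsilon$ at
the branch points of $R$ and $c=\pi$ elsewhere. This gives (1).

The links of $M$ are attached to those of $K_t$ at finitely many points, so the
loops of Lemma \ref{Lem: flat} remain local geodesics in the links of $Y_t$. Now
(2) follows from (L2) and (L3).

For $t=0$, Lemmas \ref{Lem: R} and \ref{Lem: gluing} show that $M\to Y_0$ is a
local isometric embedding, so (3) follows from (L3). The topological part of (3)
then holds for every $t$.

The complex $Y_t$ is an $n$-dimensional $K(G,1)$, and $G$ contains $\pi_1(M)$. So
$G$ is torsion-free of cohomological dimension $n$. By the dimension formula
$\dim Z=\operatorname{cd}G-1$ of \cite{Bes96}, we get $\dim\partial X_t=n-1$.

It remains to count ends. Since $Y_0$ is obtained from $K_0'\cup M$ by attaching
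a $2$-cell, the preimage of $K_0'\cup M$ in $X_0$ is connected. It is a locally
finite union of \emph{sheets}, namely convex copies of the universal covers of $M$
and of the twelve tori, and each sheet is one-ended. Two sheets with a common
point are joined by a sequence of sheets in which consecutive members share a lift
of a seam or of a diagonal. So all sheets determine the same end of $X_0$. The
rest of $X_0$ consists of hexagons, and a compact set meets only finitely many
sheets and hexagons. Hence there is no other end.
\end{proof}

\section{Cell-like inequivalence of visual boundaries}\label{Sec: main}

We can now compare the boundaries of the spaces $X_t$. Here $|t|$ is small enough
for Proposition \ref{Prop: Y}.

\begin{theorem}\label{Th: compute}
$\cN^{n-1}(\partial X_t)=0$ if and only if $t=0$.
\end{theorem}

\begin{proof}
Let $\widetilde{K}$ and $\widetilde{R}$ be the preimages of $K$ and $R$ in $X_t$,
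and let $\{M_i\}$ be the components of the preimage of $M$. Since
$\dim\widetilde{K}=2$, $\dim\widetilde{R}=1$ and $n\geq3$, the Mayer--Vietoris
sequence shows that restriction is an isomorphism
\begin{equation}\label{Eq: MV}
H_c^n(X_t)\cong\bigoplus_iH_c^n(M_i).
\end{equation}

\noindent\textbf{Claim 1. }\emph{$\cN^{n-1}(\partial X_0)=0$.}\medskip

Each $M_i$ is convex in $X_0$, so $\partial M_i\subseteq\partial X_0$. By
(\ref{Eq: delta}) and Poincar\'e duality,
$\widetilde{H}^j(\partial M_i)\cong H_{n-j-1}(M_i)$, which vanishes for $j=0,1$.
Thus each inclusion $\partial M_i\to\partial X_0$ is a probe. By (\ref{Eq: MV})
and the naturality of $\delta$, a class in $H^{n-1}(\partial X_0)$ that vanishes
on every $\partial M_i$ is zero.\medskip

\noindent\textbf{Claim 2. }\emph{If $t\neq0$, then
$\cN^{n-1}(\partial X_t)\neq0$.}\medskip

Use Proposition \ref{Prop: Y}(2) to regard $\CC$ as a convex subspace of $X_t$,
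and take $x_0=0$. This point is the center of a hexagon, so it has a Euclidean
neighborhood and lies in no $M_i$. On $\CC-\{0\}$ the map $u$ is $z\mapsto z/|z|$.

The ray $\rho$ of Lemma \ref{Lem: spiral} lies in $\widetilde{R}$, and therefore
in a single component $M_*$. As $M_*$ is contractible, $u|_{M_*}=e^{i\theta}$ for
some map $\theta$, and $\theta$ is unbounded on $\rho$. Let
$U=M_*-\widetilde{R}$. This set is open in $X_t$ and dense in $M_*$, so $\theta$
is unbounded on $U$. It is an orientable $n$-manifold, and it is connected because
$\widetilde{R}$ has codimension at least $2$. The composition
\[
\ZZ\cong H_c^n(U)\to H_c^n(X_t)\to H_c^n(M_*)
\]
is an isomorphism. So a generator of $H_c^n(U)$ gives a nonzero class
$\delta\omega\in H_c^n(X_t)$. By Proposition \ref{Prop: winding},
$\omega\in\cN^{n-1}(\partial X_t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: main}]
Take $n=k+1$, $X=X_0$ and $X'=X_t$ for a small $t\neq0$. Apply Proposition
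\ref{Prop: Y}, Theorem \ref{Th: compute} and Lemma \ref{Lem: invariance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: many}]
For each $n=3,\dots,m+2$, form the complex $Y_{t_n}$ with an $n$-manifold, where
$t_n$ is either zero or small and nonzero. Take the one-point union of these
complexes at interior points of their hexagons other than the centers. It is
nonpositively curved, each summand is locally convex, and the fundamental group
does not depend on the $t_n$. Let $X$ be its universal cover. For each $n$,
formula (\ref{Eq: MV}) still holds, and contractible manifolds of dimension other
than $n$ contribute nothing to it. So the proofs of Claims 1 and 2 show that
$\cN^{n-1}(\partial X)=0$ exactly when $t_n=0$. Lemma \ref{Lem: invariance}
distinguishes the $2^m$ choices.
\end{proof}

\begin{remark}
The conjecture of \cite{GuMn14} asserts that, for geometric actions of a group on
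CAT(0) spaces $X$ and $X'$, the limit set of a diagonal orbit in
$\partial X\times\partial X'$ projects to each factor by a cell-like map. This
already fails for the $2$-dimensional group $\pi_1(K)$. The identity $K_0\to K_t$
lifts to an equivariant quasi-isometry taking the points $9^m\zeta$ of one flat to
the points $9^me^{2imt}\zeta$ of the other. If $t/\pi$ is irrational, some fiber
of the first projection therefore contains the whole boundary circle of the second
flat. Since $u$ has degree one on that circle, the fiber is not cell-like.
\end{remark}

Our method needs a manifold of dimension at least $3$, and it distinguishes only
finitely many boundaries of any one group. It leaves the following open.\medskip

\noindent\textbf{Question. }\emph{Are any two $1$-dimensional visual boundaries of
a CAT(0) group cell-like equivalent? Can the visual boundaries of one group fall
into infinitely many cell-like equivalence classes?}

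\section{One-dimensional $\cZ$-boundaries}\label{Sec: dim one}

When the boundary is not required to be visual, a spiral can be inserted by hand.
We do this by a variant of the boundary swapping of \cite[\S7]{GuMo19} in which
only part of the boundary is replaced. Two results from that paper are needed.

\begin{enumerate}
\item[(Z1)] \cite[Lemma 3.1]{GuMo19} Let $f:P\to P'$ and $g:P'\to P$ be maps, and
let $P_0\subseteq P$ and $P_0'\subseteq P'$ satisfy $f^{-1}(P_0')=P_0$ and
$g^{-1}(P_0)=P_0'$. Suppose $gf$ is homotopic to the identity by a homotopy that
fixes $P_0$ pointwise and keeps $P-P_0$ in $P-P_0$. If $P_0'$ is a $\cZ$-set in
$P'$, then $P_0$ is a $\cZ$-set in $P$.

\item[(Z2)] \cite[Lemma 6.4]{GuMo19} If $G$ acts geometrically on a proper metric
absolute retract $X$, then every controlled $\cZ$-compactification of $X$ is a
$\cZ$-structure for $G$. Here \emph{controlled} means that two sequences in $X$ at
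bounded distance from each other cannot converge to different boundary points.
\end{enumerate}

\begin{proposition}\label{Prop: twist}
Let $X$ be a proper CAT(0) space, and let $A\subseteq X$ be a convex Euclidean or
hyperbolic plane with $\partial A\neq\partial X$. Suppose that the frontier of $A$
in $X$ is a locally finite disjoint union of geodesic lines. Then $X$ has a
controlled $\cZ$-compactification whose boundary $Z$ is the union of
$\partial X-\partial A$ and a circle, and is not probe connected.
\end{proposition}

\begin{proof}
Choose $x_0\in A$ off the frontier, and use polar coordinates at $x_0$ to identify
$A$ with $\CC$ and $\partial A$ with $S^1$. Let $W=\overline{X}-\partial A$. For
$x\in W$ put
\[
\tau(x)=\max\{s\leq|x|\mid d(\gamma_x(s),A)\leq1\}.
\]
The function $s\mapsto d(\gamma_x(s),A)$ is convex on $[0,|x|]$ and vanishes at
$0$, so it is strictly increasing where it is positive. It follows that $\tau$ is
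finite and continuous on $W$, and that $\tau(x)\to\infty$ as $x\to\partial A$. Let
$r(x)$ be the point of $A$ nearest to $\gamma_x(\tau(x))$. Then $r:W\to A$ is a
proper retraction with $\tau(x)-1\leq|r(x)|\leq\tau(x)$, and $r(x)\to z$ as
$x\to z\in\partial A$.

Define a homeomorphism of $A$ by $h(a)=a\,e^{i\log\log(|a|+3)}$. Let
$\widehat{X}=W\sqcup S^1$, and let $f:\widehat{X}\to\overline{A}$ be $hr$ on $W$
and the identity on $S^1$. Give $\widehat{X}$ the topology generated by the open
subsets of $W$ and the $f$-preimages of open subsets of $\overline{A}$. Since $hr$
is proper, $\widehat{X}$ is a compactum. Put $Z=\widehat{X}-X$.\medskip

\noindent\textbf{Claim 1. }\emph{$Z$ is a $\cZ$-set in $\widehat{X}$.}\medskip

Any homotopy of $W$ that preserves $r$ extends continuously by the identity on
$S^1$. One such homotopy is
\[
J_s(x)=\gamma_x\bigl(\tau(x)+(1-s)/s\bigr),\qquad0\leq s\leq1,
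\]
where $J_0$ is the identity. Follow it by sliding $J_1(x)$ along the geodesic to
$r(x)$. This also preserves $r$, because the $1$-neighborhood of $A$ is convex.
The result is a homotopy from the identity to $gf$, where
$g:\overline{A}\to\widehat{X}$ is $h^{-1}$ on $A$ and the identity on $S^1$. By
(Z1), there is a homotopy $J'$ of $\widehat{X}$, starting at the identity, with
$J'_s(\widehat{X})\subseteq W$ for $s>0$. Since $J_s(W)\subseteq X$ for $s>0$, the
homotopy $J_sJ'_s$ instantly moves $\widehat{X}$ off $Z$.\medskip

\noindent\textbf{Claim 2. }\emph{The compactification is controlled.}\medskip

Suppose $d(x_i,y_i)\leq b$, and that both sequences converge in $\widehat{X}$ to
points of $Z$. After passing to a subsequence, they converge in $\overline{X}$ to
a common point $z$. If $z\in W$ we are done, so assume $z\in\partial A$. Then
$r(x_i)$ and $r(y_i)$ both converge to $z$. The maps $x\mapsto\gamma_x(s)$ are
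$1$-Lipschitz, so $d(\gamma_{y_i}(s),A)\leq1+b$ for $s=\tau(x_i)-b$. Convexity
gives
\[
\tau(y_i)\geq\frac{\tau(x_i)-b}{1+b},
\]
and likewise with $x_i$ and $y_i$ exchanged. Hence the angles through which $h$
rotates $r(x_i)$ and $r(y_i)$ differ by an amount tending to $0$. So $f(x_i)$ and
$f(y_i)$ have the same limit.\medskip

\noindent\textbf{Claim 3. }\emph{No probe in $Z$ meets both $S^1$ and
$Z-S^1$.}\medskip

For $z\in Z-S^1$, the point $r(z)$ lies in the frontier of $A$. Each line of the
frontier subtends an angle of at most $\pi$ at $x_0$, so there is a bounded
continuous branch $\theta$ of the argument on the frontier. The polar angle of
$f$ defines a map $w:Z\to S^1$. On $Z-S^1$ we have $w=e^{i\phi}$, where
\[
\phi=\theta r+\log\log(|r|+3)
\]
is a proper function on $Z-S^1$. Given a probe $p:B\to Z$, write
$wp=e^{i\psi}$. The open set $p^{-1}(Z-S^1)$ is the disjoint union of the open
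sets $B_m$ on which $\phi p=\psi+2\pi m$. Since $\psi$ is bounded, $p(B_m)$ lies
in a compact subset of $Z-S^1$, so $B_m$ is also closed in $B$. As $B$ is
connected, $p^{-1}(Z-S^1)$ is empty or all of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: dim one}]
For $F_2\times\ZZ$, let $X=\Gamma\times\RR$ and $A=\ell\times\RR$, where $\Gamma$
is the $4$-valent tree and $\ell\subseteq\Gamma$ is a line. Then $\partial X$ is
the suspension of a Cantor set, which is path connected.

For the hyperbolic example, glue three copies of a hyperbolic one-holed torus
along their geodesic boundaries. Let $X$ be the universal cover, which is
CAT($-1$), and let $A$ be a component of the preimage of two of the three copies.
The fundamental group is torsion-free, hyperbolic and one-ended. So $\partial X$
is connected and locally connected \cite{BeMe91,Swa96}, and hence path connected.

In both cases $\partial X$ is $1$-dimensional and probe connected. By Proposition
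\ref{Prop: twist} and (Z2), the group also has a $\cZ$-boundary $Z$ that is not
probe connected. It contains a circle and is a countable union of compacta of
dimension at most $1$, so $\dim Z=1$. By Lemma \ref{Lem: invariance}, $Z$ is not
cell-like equivalent to $\partial X$.
\end{proof}

\end{document}
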